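\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[capitalise]{cleveref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\mathcal{G}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\nul}{\operatorname{nul}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Multiplicity one and crossings of min-max geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the $p$-width of a closed negatively curved surface is the total length of finitely many distinct primitive closed geodesics which cross exactly $p$ times. For generic metrics on any closed surface, we prove that stable geodesics occur in the widths with multiplicity at most one, and that in the multiplicity one case the Morse index and the number of crossings add up to $p$.
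\end{abstract}

\maketitle

\section{Introduction}

The $p$-widths $\omega_1\leq\omega_2\leq\cdots$ of a closed Riemannian surface $(M,g)$ are the min-max values of length over $p$-parameter sweepouts by mod $2$ cycles (see \cite{LMN}). After the work of Gaspar-Guaraco (\cite{GG}) and Dey (\cite{Dey}), they can be studied through the Allen-Cahn equation
\begin{equation}\label{AC}
\e^2\Delta u-W'(u)=0,
\end{equation}
where $W$ is an even double-well potential. Its solutions are the critical points of
\[
E_\e(u)=\int_M \e\frac{|\nabla u|^2}{2}+\frac{W(u)}{\e}.
\]
In this way Chodosh-Mantoulidis (\cite{CM}) proved that, for every $p$, there are distinct primitive closed geodesics $\gamma_i$ and positive integers $m_i$ with
\begin{equation}\label{sum}
\omega_p=\sum_i m_i\,\ell(\gamma_i).
\end{equation}
Here $\ell$ denotes length. We call $m_i$ the \emph{multiplicity} of $\gamma_i$.

In this paper we ask when the multiplicities equal one, and how $p$ can be read off from the geodesics. These are the two-dimensional forms of the Multiplicity One and Morse Index Conjectures, which we recall below. For a finite set $\Gamma$ of primitive closed geodesics, let $\ell(\Gamma)$ be its total length and $\ind(\Gamma)$ the sum of the Morse indices. Its \emph{number of crossings} is $i(\Gamma)=\sum_{q\in M}\binom{n(q)}{2}$, where $n(q)$ is the number of branches of $\Gamma$ through $q$.

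Our main result answers both questions in negative curvature:

\begin{theorem}\label{A}
Let $(M,g)$ be a closed surface with negative curvature. For every $p\geq1$ there is a finite set $\Gamma_p$ of distinct primitive closed geodesics, whose union bounds mod $2$, such that
\[
\omega_p=\ell(\Gamma_p)\qquad\text{and}\qquad i(\Gamma_p)=p.
\]
\end{theorem}

No genericity is assumed, so the theorem covers all closed hyperbolic surfaces. The Weyl law $\omega_p\sim\sqrt{\pi p\operatorname{Area}(M)}$ of \cite{LMN,CM} now gives:

\begin{corollary}
As $p\to\infty$, we have $i(\Gamma_p)/\ell(\Gamma_p)^2\to1/(\pi\operatorname{Area}(M))$.
\end{corollary}

This is the rate at which segments with uniformly random positions and directions cross each other.

\cref{A} follows from two results which hold on every closed surface.

\begin{definition}
A metric is \emph{$L$-generic} if
\begin{enumerate}
\item[(G1)] all closed geodesics of length at most $L$, iterates included, are non-degenerate;
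\item[(G2)] the lengths of the primitive ones are linearly independent over $\mathbb Q$;
\item[(G3)] at most two branches of the primitive ones pass through any point.
\end{enumerate}
\end{definition}

These metrics are dense (\cref{dense}). If $\omega_p<L$, then \eqref{sum} determines the multiplicities uniquely. We denote them by $m_p(\gamma)$, with $m_p(\gamma)=0$ if $\gamma$ does not occur. We call $\gamma$ \emph{strictly stable} if $\int_\gamma (\phi')^2-K\phi^2>0$ for all functions $\phi\neq0$ on $\gamma$, where $K$ is the Gauss curvature. For one-sided $\gamma$ this is the strict stability of its double cover.

\begin{theorem}\label{B}
Let $g$ be $L$-generic and $\omega_p<L$. If $\gamma$ is a strictly stable primitive closed geodesic, then $m_p(\gamma)\leq1$.
\end{theorem}

The proof rests on an idea of Guaraco-Marques-Neves (\cite{GMN}). Near a strictly stable embedded hypersurface, they slide a family of barriers to confine the nodal set to a neighborhood of width $O(\e)$. Farina's theorem then leaves room for only one layer.

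In \cref{B} the geodesic may cross itself and the other geodesics. The solutions change sign at each crossing, so the barriers cannot be continued around $\gamma$. We therefore change the metric by putting a Lipschitz \emph{crease} along a short arc of $\gamma$. Since $\gamma$ is strictly stable, the crease does not change $\omega_p$. It does, however, allow the sliding argument to be run on that arc alone. Finally, we recover $m_p(\gamma)$ by differentiating the width with respect to the length of the arc.

We also obtain the following index formula:

\begin{theorem}\label{Cthm}
Let $g$ be $L$-generic and $\omega_p<L$. Suppose that $m_p(\gamma)\leq1$ for all $\gamma$, and let $\Gamma=\{\gamma:m_p(\gamma)=1\}$. Then $\Gamma$ bounds mod $2$ and
\[
\ind(\Gamma)+i(\Gamma)=p.
\]
\end{theorem}

For this we compute the Morse index of the solutions of \eqref{AC} converging to $\Gamma$. Each crossing contributes one negative direction. It also carries two translations, and we match these with the normal variations of the two branches.

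\subsection{Multiplicity and index in min-max theory}
In ambient dimensions $3$ to $7$, Marques and Neves conjectured that for generic metrics the $p$-width is attained with multiplicity one by a minimal hypersurface of index $p$. Multiplicity one was proved by Zhou (\cite{Zhou}), and the index formula by Marques-Neves (\cite{MN}). In dimension three, Chodosh-Mantoulidis (\cite{CM3}) obtained the corresponding statements for \eqref{AC}.

Surfaces behave differently. Aiex (\cite{Aiex}) found higher multiplicity on ellipsoids. Marx-Kuo, Sarnataro and Stryker (\cite{MSS}) showed that it occurs for an open set of metrics on $S^2$, so that no generic multiplicity one theorem can hold. Their paper is the closest earlier work. It also proves that the geodesics in \eqref{sum} can be chosen with index at most $p$ and with at most $p$ crossings. As far as we know, multiplicity one for all $p$ was not known on any negatively curved surface, and neither was the matching lower bound for the number of crossings.

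\subsection{Allen-Cahn interfaces on surfaces}
Mantoulidis (\cite{Man}) showed that solutions of index one converge to geodesics with at most one crossing. The proof of \eqref{sum} in \cite{CM} treats arbitrary bounded index by using the sine-Gordon potential, for which Liu-Wei (\cite{LW}) classified the entire solutions of finite index. Solutions of bounded index with multiplicity two on unstable geodesics were constructed by Liu-Pacard-Wei (\cite{LPW}).

The theorem of \cite{GMN} applies to a stable geodesic which is simple and disjoint from the rest of the interface. It holds for arbitrary sequences of solutions, whereas \cref{B} concerns only the min-max values. We do not treat unstable geodesics with multiplicity.

\subsection*{Example 1.} Let $M$ be orientable and negatively curved. Since $\Gamma_1$ bounds mod $2$, each of its geodesics meets the others an even number of times. Hence $\Gamma_1$ consists of one figure eight and of simple geodesics which meet nothing else.

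\subsection*{Example 2.} On a nearly round ellipsoid, the principal ellipses have indices $1,2,3$ and meet pairwise in two points. For two distinct ellipses, $\ind+i$ equals $5$, $6$ or $7$. So, under the hypotheses (G1)--(G3), if $\omega_4$ or $\omega_8$ is the length of two ellipses, then it is the length of a doubled one. Compare \cite{Aiex}.

\section{Organization}

\cref{notation} fixes the notation and \cref{known} collects the results we use about \eqref{AC}. \cref{metrics} describes three perturbations of the metric. \cref{proofB} proves \cref{B}, using barriers constructed in \cref{proofbarriers}. \cref{structure} describes multiplicity one solutions near their crossings. \cref{proofC} proves \cref{Cthm}, and \cref{proofA} proves \cref{A}.

\section{Notation}\label{notation}

We write $c,C$ for positive constants independent of $\e$, and we pass to subsequences without relabeling. Fermi coordinates along a geodesic are denoted by $(x,y)$. In them $g=G^2dx^2+dy^2$, with $G=1$ and $G_y=0$ on $\{y=0\}$, and $G_{yy}=-KG$.

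We use two potentials. For both, all solutions of \eqref{AC} on $M$ satisfy $|u|\leq1$.

\medskip
\begin{tabular}{ll}
$W_1$ & is $(1-t^2)^2/4$; it is used for \cref{B}.\\
$W_2$ & is $(1+\cos\pi t)/\pi^2$ on $[-1,1]$; it is used for \cref{Cthm}.\\
& We extend it to be smooth, even, and increasing with quadratic growth for $t>1$.\\
$\psi$ & is the increasing solution of $\psi''=W'(\psi)$ with $\psi(0)=0$, $\psi(\pm\infty)=\pm1$.\\
$\sigma$ & is $\int_\R(\psi')^2=\int_\R2W(\psi)$.\\
$\ind(u),\nul(u)$ & are the index and nullity of the second variation of $E_\e$ at $u$.\\
$D_r(z)$ & is the disc of radius $r$ about $z$, and $D_r=D_r(0)$.
\end{tabular}
\medskip

A \emph{kink} is a function $\pm\psi(n\cdot z-b)$ on $\R^2$ with $|n|=1$. The \emph{energy measure} of $u$ is the measure whose density is the integrand of $E_\e$.

\section{Results on the Allen-Cahn equation}\label{known}

\subsection{Min-max}
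Let $\mathcal F_p$ be the class of compact symmetric subsets of $H^1(M)\setminus\{0\}$ with cohomological $\mathbb Z_2$-index at least $p+1$. This class is preserved by odd continuous maps of $H^1(M)\setminus\{0\}$. Set $c_\e(p)=\inf_{A\in\mathcal F_p}\max_AE_\e$.

\begin{theorem}[\cite{GG,Dey}; see {\cite[Section 2]{CM}} for surfaces]\label{minmax}
For either potential, $c_\e(p)\to\sigma\omega_p$ as $\e\to0$. For small $\e$ there is a solution $u$ with $E_\e(u)=c_\e(p)$ and $\ind(u)\leq p\leq\ind(u)+\nul(u)$.
\end{theorem}

\begin{theorem}[\cite{CM}]\label{geod}
Let $W=W_2$, and let $u_j$ be solutions on $M$ with $\e_j\to0$ and with bounded energy and index. Then a subsequence of the energy measures converges to $\sigma$ times the length measure of a finite sum of closed geodesics with integer multiplicities.
\end{theorem}

The energy for the metric $e^{2f}g$ is
\[
E_\e(u;f)=\int_M\Big(\e\frac{|\nabla u|^2}{2}+e^{2f}\frac{W(u)}{\e}\Big)\,dA_g .
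\]
This makes sense for Lipschitz $f$. Its critical points are $C^2$ solutions of $\e^2\Delta u=e^{2f}W'(u)$. The min-max value $c_\e(p;f)$ is nondecreasing in $f$, and
\begin{equation}\label{lip}
|\log c_\e(p;f)-\log c_\e(p;f')|\leq2\|f-f'\|_\infty .
\end{equation}
We write $d\nu_u=2e^{2f}W(u)\e^{-1}dA_g$.

The next lemma is a form of Struwe's monotonicity trick (\cite{Struwe}). Derivatives of widths were used in \cite{MNS,GGW} to prove equidistribution.

\begin{lemma}\label{derivative}
Fix $\e$ and Lipschitz functions $f,\dot f$. Suppose that $c(\tau)=c_\e(p;f+\tau\dot f)$ has right derivative $c'$ at $\tau=0$. Then $E_\e(\cdot\,;f)$ has a critical point $u$ at level $c(0)$ with $\int\dot f\,d\nu_u\geq c'$.
\end{lemma}

\begin{proof}
Write $E^\tau=E_\e(\cdot\,;f+\tau\dot f)$. For small $\tau>0$ choose $A\in\mathcal F_p$ with $\max_AE^0\leq c(0)+\tau^2$. Then $\max_AE^\tau\leq c(\tau)+C\tau$. Run the negative $H^1$-gradient flow of $E^\tau$ for unit time. The image of $A$ lies in $\mathcal F_p$, so the trajectory of some $u_\tau\in A$ stays in $\{E^\tau\geq c(\tau)\}$.

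This trajectory loses at most $C\tau$ of energy. Hence it has length $O(\sqrt\tau)$ and contains a point where the gradient is $O(\sqrt\tau)$. By the Palais-Smale property, $u_\tau$ subconverges in $H^1$ to a critical point $u$ of $E^0$ at level $c(0)$. Now divide
\[
E^\tau(u_\tau)-E^0(u_\tau)\geq c(\tau)-c(0)-\tau^2
\]
by $\tau$ and let $\tau\to0$.
\end{proof}

\subsection{Limit interfaces}
The stress tensor of a solution,
\[
T=\Big(\e\frac{|\nabla u|^2}{2}+\frac{W(u)}{\e}\Big)g-\e\,du\otimes du,
\]
is divergence free.

\begin{theorem}[Hutchinson-Tonegawa \cite{HT}; see \cite{Guaraco,Man} for Riemannian metrics]\label{HT}
Let $u_j$ be solutions on an open set, for smoothly converging metrics, with $\e_j\to0$, $|u_j|\leq1$ and locally bounded energy. After passing to a subsequence, there is a stationary integral $1$-varifold $V$ such that:
\begin{enumerate}
\item the energy measures and the measures $2W(u_j)\e_j^{-1}dA$ converge to $\sigma\|V\|$;
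\item $T_j\,dA\to\sigma\,\tau\otimes\tau\,\|V\|$, where $\tau$ is the unit tangent of $V$;
\item $u_j\to\pm1$ locally uniformly off the support of $V$;
\item this limit changes sign exactly across the edges of odd multiplicity.
\end{enumerate}
\end{theorem}

Here $V$ is a locally finite geodesic network by \cite{AA}. Where the metric is smooth we also have the standard decay estimate
\begin{equation}\label{decay}
1-|u|+\e|\nabla u|+\e^2|\nabla^2u|\leq Ce^{-cd/\e},
\end{equation}
at the center of any disc of radius $d$ on which $u$ does not vanish.

\subsection{Entire solutions}
In this subsection $\e=1$.

\begin{theorem}[Farina \cite{Farina}; see also \cite{GMN,HLSWW}]\label{farina}
Let $W=W_1$. A solution on $\R^2$ whose nodal set lies in a strip is either $\pm1$ or a kink parallel to the strip.
\end{theorem}

\begin{theorem}[Liu-Wei \cite{LW}, using \cite{WW}]\label{liuwei}
Let $W=W_2$, and let $U$ be a nonconstant solution on $\R^2$ with $|U|<1$ and finite index. Then $U$ belongs to an explicit family of solutions with $2m$ ends, $m\geq1$. Its blow-down is a union of $m$ distinct lines with multiplicity one, and along each end $U$ converges exponentially to a kink. If $m=1$, then $U$ is a kink. If $m=2$, then $U$ has index one, and every bounded solution of $\Delta\phi=W''(U)\phi$ has the form $b\cdot\nabla U$ with $b\in\R^2$.
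\end{theorem}

\section{Perturbations of the metric}\label{metrics}

The generic absence of triple points in the next lemma is also proved in \cite{MSS}.

\begin{lemma}\label{dense}
For every $L$, the $L$-generic metrics are dense in the smooth topology.
\end{lemma}

\begin{proof}
By the bumpy metric theorem (\cite{Anosov}), we may assume (G1) up to length $L+1$. There are then finitely many such geodesics. They persist under small perturbations, and no others of length at most $L$ appear.

Suppose that three or more branches pass through $q$. Near $q$, replace one branch by a nearby geodesic segment missing $q$. Join it to the old branch along two arcs which meet no other branch. The new curve has small curvature, supported on these arcs, and a small conformal factor supported near the arcs makes it a geodesic. Finitely many such steps give (G3).

Finally, take a conformal factor supported near an arc which lies on only one geodesic, with zero normal derivative along the arc. It changes the length of that geodesic alone. This gives (G2).
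\end{proof}

From now on $g$ is $L$-generic and $\omega_p<L'<L$. Let $\G$ be the finite set of primitive closed geodesics of length at most $L$. We use two remarks.

\begin{enumerate}
\item[(R1)] If smooth metrics converge to $g$ in $C^1$, then their closed geodesics of length at most $L'$ subconverge in $C^1$ to covers of elements of $\G$.
\item[(R2)] Let $g'$ be $C^0$-close to $g$. If $\omega_p(g')=\sum_{\gamma\in\G}m_\gamma\ell_{g'}(\gamma)$ with integers $m_\gamma\geq0$, then $m_\gamma=m_p(\gamma)$ for all $\gamma$.
\end{enumerate}
The first is the Arzel\`a-Ascoli theorem. The second follows from (G2) and the continuity of $\omega_p$, because only finitely many combinations are possible.

\subsection{Creasing a stable geodesic}
Let $\gamma\in\G$ be strictly stable. Choose a Fermi chart $(-4r,4r)^2$ along $\gamma$ which meets the curves of $\G$ only in the single arc $\{y=0\}$. Fix $\chi\in C_c^\infty((-3r,3r))$ with $0\leq\chi\leq1$ and $\chi=1$ on $[-2r,2r]$. Fix also a nonzero $h_0\in C_c^\infty((-r,r))$ with $h_0\geq0$. Put
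\[
f_1=\chi(x)\chi(y)|y|,\qquad h=h_0(x)\chi(2y),\qquad f_{s,t}=sf_1+th,\qquad \ell(t)=\int_\gamma e^{th}.
\]

\begin{lemma}\label{crease}
There is $s_0>0$ such that, for $(s,t)\in[0,s_0]^2$,
\[
\lim_{\e\to0}c_\e(p;f_{s,t})=\sigma\big[\omega_p+m_p(\gamma)(\ell(t)-\ell(0))\big].
\]
\end{lemma}

\begin{proof}
For $\eta\in(0,1)$, let $f^\eta$ be obtained from $f_{s,t}$ by replacing $|y|$ with $\sqrt{y^2+\eta^2}$. Then $\|f^\eta\|_{C^1}\leq Cs_0$, and every curve of $\G$ is a geodesic of $g'=e^{2f^\eta}g$. We claim that, for $s_0$ small independently of $\eta$, every closed $g'$-geodesic $\beta$ of length at most $L'$ covers a curve of $\G$.

By (R1), $\beta$ is close to a cover of some curve of $\G$. If that curve is not $\gamma$, then $\beta$ misses the support of $f^\eta$. It is then a $g$-geodesic, and the claim holds.

Otherwise $\beta$ lifts to a thin tube in the normal bundle of $\gamma$. Let $\varrho>0$ satisfy $-\varrho''-K\varrho=\lambda\varrho$ on $\gamma$; here $\lambda>0$ by strict stability. For small $a>0$, the curve $\{|y|=a\varrho(x)\}$ has $g$-curvature $a\lambda\varrho+O(a^2)$ with respect to its outer normal $n$. On it $\partial_nf^\eta\geq-Cs_0a$, because $n$ is vertical up to $O(a)$ and $y\,\partial_yf^\eta\geq0$ in the tube. So these curves are strictly convex for $g'$. Hence $|y|/\varrho$ has no positive maximum on $\beta$, and $\beta$ covers $\gamma$.

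By \eqref{sum} for $g'$ and (R2), we get $\omega_p(g')=\omega_p+m_p(\gamma)(\ell_{g'}(\gamma)-\ell(0))$. Apply \cref{minmax} to $g'$, and let $\eta\to0$ using \eqref{lip}.
\end{proof}

\subsection{Flattening the crossings}

\begin{lemma}\label{flatten}
Let $\Gamma\subset\G$. There are smooth metrics $g'$, arbitrarily $C^1$-close to $g$ and flat near the crossings of $\Gamma$, with the following properties. The primitive closed $g'$-geodesics of length at most $L'$ belong to $\G$. Each curve of $\G$ is a non-degenerate $g'$-geodesic, with the same length and index as for $g$.
\end{lemma}

\begin{proof}
In polar normal coordinates at a crossing, $g=d\rho^2+J^2d\theta^2$ with $J=\rho+O(\rho^3)$. Replace $J$ by $\rho+\chi_0(\rho/a)(J-\rho)$, where $\chi_0=0$ on $[0,1]$ and $\chi_0=1$ on $[2,\infty)$. As $a\to0$, the new metrics $g_a$ converge to $g$ in $C^1$ and stay bounded in $C^2$.

Radial lines remain geodesics of the same length, and by (G3) no other branch enters the discs. Along each curve of $\G$ the curvature converges in $L^1$. So non-degeneracy and index are preserved.

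Suppose there were other closed geodesics $\beta_a$ of length at most $L'$. By (R1) they converge to a cover $\beta$ of a curve of $\G$. Parametrize $\beta_a$ and $\beta$ with constant speed on $[0,1]$, so that their difference is normal at $0$. Both solve the geodesic equation of $g_a$. Its coefficients are uniformly Lipschitz and agree with those of $g$ outside the shrinking discs. Hence the normalized differences subconverge in $C^1$ to a nonzero periodic normal Jacobi field along $\beta$. This contradicts (G1).
\end{proof}

\section{Proof of \cref{B}}\label{proofB}

Here $W=W_1$. The proof has three steps. We first select solutions for a creased metric which detect $m_p(\gamma)$. A sliding argument then confines their nodal sets to within $O(\e)$ of the crease. Finally, \cref{farina} bounds their energy. The last two steps follow the scheme of \cite{GMN}.

The barriers are provided by the next lemma, which is proved in \cref{proofbarriers}. Their zero sets are parabolas bending away from the crease, so no information is needed at the ends of the arc.

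\begin{lemma}\label{barriers}
Let $f=f_{s,t}$ with $s>0$. There are positive constants $\delta<b<r$, $\beta$ and $\Lambda$ with the following property. For $|x_0|\leq r$ and small $\e$, there is a continuous family of smooth functions $v_Y$, $Y\in[\Lambda\e,2\delta]$, on $B=[x_0-b,x_0+b]\times[-b,b]$ such that:
\begin{enumerate}
\item $\e^2\Delta v_Y-e^{2f}W'(v_Y)>0$;
\item $v_Y<1-\beta\e$ in $B$, and $v_Y<-1$ on $\partial B\cap\{y\leq\delta\}$;
\item $v_{2\delta}<-1$ in $B\cap\{y\leq\delta\}$;
\item $v_{\Lambda\e}(x_0,y)\geq1-\beta\e-Ce^{-cy/\e}$ for $0\leq y\leq b$.
\end{enumerate}
\end{lemma}

\begin{proof}[\textbf{Proof of \cref{B}}]
Let $m=m_p(\gamma)$. We may assume $\gamma\in\G$.

\medskip
\noindent\textbf{Choosing the solutions.} Take $\e_j\to0$ and put $c_j(s,t)=c_{\e_j}(p;f_{s,t})$. These functions are uniformly Lipschitz on $[0,s_0]^2$, and $\partial_sc_j\geq0$. By \cref{crease},
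\[
\iint\partial_sc_j\to0\qquad\text{and}\qquad\iint\big(\partial_tc_j-\sigma m\ell'(t)\big)\to0.
\]
Along a subsequence, $\partial_sc_j\to0$ almost everywhere. By Fatou's lemma, $\limsup_j\partial_tc_j\geq\sigma m\ell'(t)$ on a set of positive measure. Fix an interior point $(s,t)$ where both statements hold and all $c_j$ are differentiable. Pass to a subsequence realizing the $\limsup$, and put $f=f_{s,t}$.

Choose $\Lambda_j\to\infty$ with $\Lambda_j\partial_sc_j(s,t)\to0$. Apply \cref{derivative} with $\dot f=h-\Lambda_jf_1$. We get critical points $u_j$ of $E_{\e_j}(\cdot\,;f)$, with bounded energy, such that
\begin{equation}\label{lower}
\liminf_j\int(h-\Lambda_jf_1)\,d\nu_{u_j}\geq\sigma m\ell'(t).
\end{equation}
In particular $\int f_1\,d\nu_{u_j}\to0$. The metric $e^{2f}g$ is smooth on $\{|x|<2r,\ 0<|y|<2r\}$. By \cref{HT}, $|u_j|\to1$ locally uniformly there. By \eqref{decay}, the convergence is exponentially fast in $1/\e_j$.

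\medskip
\noindent\textbf{Sliding.} Write $\e=\e_j$, and let $u=\pm u_j$, with the sign chosen so that $u\to1$ for $y>0$. For large $j$ we have $u>1-\beta\e$ on $B\cap\{y\geq\delta\}$, and $u\geq-1$ everywhere. By (2) and (3) of \cref{barriers}, $u>v_Y$ on $\partial B$ for all $Y$, and $u>v_{2\delta}$ in $B$.

Now decrease $Y$. At a first contact point, $u-v_Y$ would have an interior zero minimum, while (1) gives $\Delta(u-v_Y)<0$ there. Hence $u>v_{\Lambda\e}$. The same argument applies for $y<0$. By (4),
\begin{equation}\label{trap}
1-|u_j(x,y)|\leq Ce^{-c|y|/\e}+C\e\qquad\text{for }|x|\leq r,\ |y|\leq b.
\end{equation}

\medskip
\noindent\textbf{Counting the layers.} Fix $|x|<r$ and let $a=e^{2th_0(x)}$. The blow-ups of $u_j$ at $(x,0)$, at scale $\e$, subconverge to solutions $U$ of $\Delta U=aW'(U)$. By \eqref{trap}, the nodal set of $U$ lies in a horizontal strip. By \cref{farina}, $U=\pm1$ or $U=\pm\psi(\sqrt a\,(y-y_0))$.

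The bound \eqref{trap} also controls the tails of $W(u_j)/\e$, uniformly in $x$. Therefore the integrals
\[
\int_{-b}^b\frac{2e^{2f}W(u_j)}{\e}\,G\,dy
\]
are uniformly bounded, and their $\limsup$ is at most $\sigma\sqrt a$. The region $\{|y|\geq b\}$ contributes nothing to $\lim\int h\,d\nu_{u_j}$. Fatou's lemma gives
\[
\limsup_j\int h\,d\nu_{u_j}\leq\sigma\int h_0e^{th_0}\,dx=\sigma\ell'(t).
\]
Since $\ell'(t)>0$, comparison with \eqref{lower} yields $m\leq1$.
\end{proof}

\section{Proof of \cref{barriers}}\label{proofbarriers}

The crease exerts a force of order one. This allows us to use a barrier of the simplest kind, a profile lowered by a constant, as in \cite{Chen}.

Near $(x_0,0)$ we have $f=s|y|+th_0(x)$. Let $f^+=sy+th_0(x)$ be the smooth function which agrees with $f$ for $y\geq0$. Let $d=d_Y$ be the signed distance, in the metric $e^{2f^+}g$, to the parabola
\[
y=Y+\frac s4(x-x_0)^2,
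\]
taken positive above it. Then $|\nabla d|_g^2=e^{2f^+}$. For $Y=0$, the curvature of the parabola at $(x_0,0)$ in this metric is $e^{-f^+}(s-s/2)>0$.

Take $b$ small and $\delta=sb^2/16$. Then, for $0\leq Y\leq2\delta$ and uniformly in $x_0$, the function $d$ is smooth on $B$, it satisfies $\Delta_gd\geq c_0>0$, and it is comparable to $y-Y-\frac s4(x-x_0)^2$. Define
\[
v_Y=\psi(d/\e)-\beta\e .
\]
With $\psi$ and $\psi'$ evaluated at $d/\e$, we compute
\[
\e^2\Delta v_Y-e^{2f}W'(v_Y)=\e\big[\psi'\Delta d+\beta e^{2f}W''(\psi)\big]+(e^{2f^+}-e^{2f})W'(\psi)+O(\e^2).
\]
We have $W''(\psi)\geq1$ outside a compact interval, and on that interval $\psi'$ is bounded below. So for small $\beta$ the bracket is at least some $c_1>0$.

The second term vanishes for $y\geq0$. For $y<0$ and $Y\geq\Lambda\e$, it is bounded by
\[
C|y|e^{-c(Y+|y|)/\e}\leq C\e e^{-c\Lambda}.
\]
Taking $\Lambda$ large and then $\e$ small gives (1).

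On the lateral sides of $B$ the parabola has height at least $4\delta$. Hence $d\leq-c\delta$ on $\partial B\cap\{y\leq\delta\}$. The same bound holds on $B\cap\{y\leq\delta\}$ when $Y=2\delta$. At such points $v_Y\leq-1-\beta\e/2$, which gives (2) and (3). Finally, (4) follows from the exponential convergence of $\psi$ to $1$. \qed

\section{Multiplicity one solutions near their crossings}\label{structure}

From now on $W=W_2$. We show that a line or a cross persists at all scales down to $\e$.

\begin{lemma}\label{cone}
Let $u_j$ be solutions on $D_5\subset\R^2$, for metrics converging smoothly to the Euclidean one, with $\e_j\to0$, $|u_j|\leq1$ and bounded index. Suppose that the energy measures converge to $\sigma\mathcal H^1|_\C$, where $\C$ is a line or a union of two lines through $0$. After passing to a subsequence, there are points $z_j\to0$ such that:
\begin{enumerate}
\item[(a)] if $\rho_j\to0$ and $\rho_j/\e_j\to\infty$, then the energy measures of $u_j(z_j+\rho_j\,\cdot)$ converge to $\sigma\mathcal H^1|_\C$;
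\item[(b)] $u_j(z_j+\e_j\,\cdot)$ converges to a solution $U$ with blow-down $\C$, which is a kink or has four ends.
\end{enumerate}
If $\C$ is a line, then $z_j$ can be any sequence of zeros of $u_j$ tending to $0$.
\end{lemma}

\begin{proof}
Fix $\kappa>0$, small compared with the angles between the rays of $\C$. Call $(z,\rho)$ \emph{good} if the energy measure of $u_j(z+\rho\,\cdot)$ is $\delta$-close to $\sigma\mathcal H^1|_\C$ on $D_4$, in the bounded Lipschitz distance. By \cref{HT} and Allard's regularity theorem, we can fix $\delta$ so that:
\begin{enumerate}
\item[(i)] if $(z,\rho)$ is good, $j$ is large and $\e_j/\rho$ is small, then the zeros of $u_j(z+\rho\,\cdot)$ in $D_3$ lie within $\kappa$ of $\C$;
\item[(ii)] a stationary integral varifold which is $\delta$-close to $\C$ consists, in $D_3\setminus D_{1/2}$, of one segment of multiplicity one near each ray;
\item[(iii)] a translate of $\C$ which is $\delta$-close to $\C$ has the form $\C+b$ with $|b|<\kappa/2$.
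\end{enumerate}
A \emph{chain} is a sequence of good pairs $(z^i,2^{-i})$, $0\leq i\leq m$, with $|z^0|\leq\kappa$ and $|z^{i+1}-z^i|\leq\kappa2^{-i}$.

\begin{claim*}
Given chains with $2^{m_j}\e_j\to0$, the rescaled energy measures at their last pairs subconverge to a translate of $\C$, with multiplicity one.
\end{claim*}

This is clear if $m_j$ is bounded, so let $m=m_j\to\infty$. The limit is a stationary integral varifold $V$ in $\R^2$. By (ii) at all larger scales, outside $D_1$ it consists of one half-line for each ray of $\C$. Let $\tau$ be the direction of a ray, and $\tau'$ that of the corresponding half-line.

Measure $z$ from the last center. Let $\chi$ be a $0$-homogeneous cutoff equal to $1$ in a sector about $\tau$ and to $0$ near the other rays. Let $\lambda$ be radial, with $\lambda=0$ on $D_1$ and $\lambda=1$ outside $D_2$. Test $\operatorname{div}T_j=0$ with constant vectors multiplied by $\chi(z)(\lambda(2^mz)-\lambda(z))$. The Christoffel terms tend to zero. By (i) and \eqref{decay}, the term containing $\nabla\chi$ is at most
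\[
C\sum_{i\leq m}\frac{2^{-i}}{\e_j}\exp\Big(-c\frac{2^{-i}}{\e_j}\Big)\to0 .
\]
By \cref{HT}(2), the two remaining terms converge to $\sigma\tau'$ and $-\sigma\tau$. Hence $\tau'=\tau$.

If $\C$ is a line, then $V$ has density one at infinity, so it is a line. If $\C$ is a cross, then $V$ has non-parallel ends, so it has a vertex. By \cref{HT}(4) the total multiplicity at this vertex is even, hence at least four. The density at the vertex is then at least the density at infinity, which is two. By the monotonicity formula, $V$ is a cone. This proves the claim.

By the claim and (iii), a chain can be prolonged as long as $2^m\e_j$ is small. Start from $z^0=0$, take a longest chain with $2^{-m}\geq\e_j$, and let $z_j$ be its last center. Then $2^m\e_j$ is bounded below and $|z_j-z^i|\leq2\kappa2^{-i}$. If $\C$ is a line and a sequence of zeros is given, we can use it for all the centers, because the limits then contain the origin.

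The claim applies to the initial segments of these chains. So every limit in (a) is a translate of $\C$, at bounded distance from $\C$. Its dilations by all factors $2^i$ are limits of the same kind, so it equals $\C$. In the cross case, the same reasoning at fixed scales gives $z_j\to0$.

Finally, $u_j(z_j+\e_j\,\cdot)$ subconverges to an entire solution $U$ of finite index. By (a) and a diagonal argument, its blow-down is $\C$. Now (b) follows from \cref{liuwei}.
\end{proof}

Let $\Gamma$ be a finite set of primitive closed geodesics with only double points. We call these points \emph{vertices}, and the components of the rest of $\Gamma$ \emph{edges}. Suppose that the metric is flat near the vertices. Let $u_j$ be solutions of bounded index whose energy measures converge to $\sigma\mathcal H^1|_\Gamma$. At each vertex $v$, \cref{cone} gives points $z_v=z_{v,j}\to v$ and a four-end solution $U_v$.

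We now drop the index $j$ and pass to the metric $\e^{-2}g$. Let $d$ be the distance to the points $z_v$.

\begin{corollary}\label{graphs}
For every $\delta>0$ there is $R$ such that the following holds for large $j$. In $\{d\geq R/8\}$, the nodal set consists of one graph $y=Y_e(x)$ over each edge $e$, with $|Y_e'|+\e|Y_e|\leq\delta$. Near $z_v$, the graphs lie within $\delta d$ of the four rays from $z_v$ parallel to the edges. On the disc of radius $1/\delta$ about any point $(x_0,Y_e(x_0))$, the solution is $\delta$-close in $C^2$ to $\pm\psi(y-Y_e(x_0))$.
\end{corollary}

\begin{proof}
Consider any zeros $q_j$ with $d(q_j)\to\infty$, and let $\rho_j=\min\{d(q_j),1/\e\}$. By \cref{cone}(a) and \cref{HT}, at scale $\rho_j$ the nodal set near $q_j$ converges to a single branch, and so does the energy, with multiplicity one. Hence, if $r_j/\rho_j\to0$ slowly enough, \cref{cone} applies at scale $r_j$ about $q_j$, with $\C$ a line parallel to the edge.

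Part (b) gives the closeness to the kink. Parts (a) and (b) together show that any two zeros near the same branch, at distance small compared with $\rho_j$, are joined by an almost horizontal segment. So the nodal set near an edge is a graph of small slope over a nonempty closed set. By the closeness to the kink, this set is also open.
\end{proof}

\section{Proof of \cref{Cthm}}\label{proofC}

We keep the setting of \cref{graphs}. The main step is the following count.

\begin{proposition}\label{index}
If the geodesics of $\Gamma$ are non-degenerate, then $\ind(u)=\ind(\Gamma)+i(\Gamma)$ and $\nul(u)=0$ for large $j$.
\end{proposition}

For smooth interfaces of multiplicity one, a result of this kind is proved in \cite{CM3}. As there, we split a variation into a normal displacement and a remainder. The new point is the treatment of the vertices.

In the rescaled metric, put
\[
Q(\phi)=\int|\nabla\phi|^2+W''(u)\phi^2,\qquad N(\phi)=\int\frac{\phi^2}{1+d^2},
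\]
with $N=0$ if there are no vertices. We also write $Q(\cdot,\cdot)$ for the associated bilinear form. For sections $\xi$ of the normal bundle of $\Gamma$, put
\[
I(\xi)=\int_\Gamma(\xi')^2-\e^2K\xi^2,\qquad\|\xi\|^2=\int_\Gamma(\xi')^2+\e^2\xi^2.
\]
For functions on $M$, $\|\cdot\|$ is the $H^1$ norm. We write $o(1)$ for quantities which tend to zero when first $j\to\infty$ and then $R\to\infty$.

\subsection{The edges}
Fix $r>0$ small, so that $g$ is flat on the $g$-discs of radius $4r$ about the vertices. On an edge, let $x$ run between the $x$-coordinates of the points $z_v$ at its ends. Let $s(x)$ be the minimum of $r/\e$ and the distance to these ends. For a small fixed $\theta>0$, the strips
\[
S_e=\{s>R/4,\ |y-Y_e|<2\theta s\}
\]
are disjoint. Let $\eta_0\in C_c^\infty((-2,2))$ equal $1$ on $[-1,1]$. In $S_e$ put
\[
\eta=\eta_0\Big(\frac{y-Y_e}{\theta s}\Big),\qquad w=u_y,\qquad\hat w=\eta w.
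\]
Any $\phi\in H^1(M)$ which vanishes on $\{d\leq R\}$ decomposes as
\begin{equation}\label{dec}
\phi=\xi(x)\hat w+\phi^\perp,\qquad\int\phi^\perp\hat w\,dy=0\ \text{ on each fiber of each strip}.
\end{equation}
Here $\xi$ is a normal section of $\Gamma$ which vanishes where $s\leq R/2$.

Next, let $\chi_v$ be a cutoff supported in $D_{3r/\e}(v)$ and equal to $1$ on $D_{2r/\e}(v)$. We take $|\nabla\chi_v|\leq C\e$, with $\chi_v$ depending only on $x$ in each strip. Given vectors $b_v\in\R^2$, put
\[
Z=\sum_v\chi_v\,b_v\cdot\nabla u,\qquad\zeta=\sum_v\chi_v\,b_v\cdot\partial_y .
\]
Since the discs are flat, $b_v\cdot\nabla u$ solves the linearized equation exactly. The function $\zeta$ is a normal section of $\Gamma$, and $\|\zeta\|^2$ is comparable to $\e\sum|b_v|^2$.

\begin{lemma}\label{edges}
For $\phi$ as in \eqref{dec}, with $R$ and $j$ large,
\begin{gather*}
Q(Z+\phi)=\sigma I(\zeta+\xi)+Q(\phi^\perp)+o(1)\big(\|\zeta\|^2+\|\xi\|^2+\|\phi^\perp\|^2\big),\\
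Q(\phi^\perp)\geq c\|\phi^\perp\|^2,\qquad N(\phi)\leq C\big(\|\xi\|^2+\|\phi^\perp\|^2\big).
\end{gather*}
The constants $c$ and $C$ do not depend on $R$ or $j$.
\end{lemma}

\begin{proof}
Hardy's inequality gives $\int\xi^2/s^2\leq C\|\xi\|^2$, and the bound for $N$ follows.

The operator $-\partial_y^2+W''(\psi)$ is nonnegative with kernel spanned by $\psi'$, and it has a spectral gap. By \cref{graphs} and the orthogonality in \eqref{dec}, on each fiber
\[
\int\big((\phi^\perp_y)^2+W''(u)(\phi^\perp)^2\big)G\,dy\geq c\int\big((\phi^\perp_y)^2+(\phi^\perp)^2\big)G\,dy .
\]
Outside the strips, $W''(u)\geq c$ on the support of $\phi^\perp$. This proves the bound for $Q(\phi^\perp)$.

By \eqref{decay}, the derivatives of $u$ decay like $e^{-c|y-Y_e|}$ in the strips. Any term containing $\nabla\eta$ therefore carries a factor $e^{-cs}$, and is an error by Hardy's inequality. We omit such terms. By \cref{graphs}, uniformly on the fibers,
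\begin{equation}\label{fiber}
\int\hat w^2\,dy=\sigma+o(1),\qquad\int\eta^2(u_x^2+w_x^2)\,dy=o(1).
\end{equation}
Let $k=G_y/G$. When integrated against derivatives of $u$, the coefficients behave as
\[
G=1+o(1),\qquad k=o(\e),\qquad k_x=o(\e^2),\qquad k_y=-\e^2K+o(\e^2),
\]
because $\e|Y_e|=o(1)$.

Differentiate \eqref{AC} in $y$ and integrate by parts. For $\varphi$ supported in a strip, this gives
\begin{equation}\label{comm}
Q(w,\varphi)=\int2kG^{-2}u_x\varphi_x+\varphi\,\langle\nabla k,\nabla u\rangle .
\end{equation}
We also use the identity
\begin{equation}\label{prod}
Q(\varrho w,\varphi)=Q(w,\varrho\varphi)+\int\langle\nabla\varrho,\,w\nabla\varphi-\varphi\nabla w\rangle .
\end{equation}

\emph{The term $Q(\xi\hat w)$.} Take $\varrho=\xi\eta$ and $\varphi=\varrho w$. The last integral in \eqref{prod} is $(\sigma+o(1))\int(\xi')^2$. In \eqref{comm} for $Q(w,\varrho^2w)$, the term $k_y\varrho^2w^2$ gives $-\sigma\e^2\int K\xi^2$. The term
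\[
2kG^{-2}\varrho^2u_xw_x=kG^{-2}\varrho^2\,\partial_y(u_x^2)
\]
gives $o(\e^2)\int\xi^2$, after integrating by parts in $y$ and using \eqref{fiber}. The remaining terms are $o(1)\|\xi\|^2$. Thus $Q(\xi\hat w)=\sigma I(\xi)+o(1)\|\xi\|^2$.

\emph{The term $Q(\xi\hat w,\phi^\perp)$.} By \eqref{comm}, $Q(w,\xi\eta\phi^\perp)=o(1)\|\xi\|\|\phi^\perp\|$. Up to an error of the same size, the last integral in \eqref{prod} is
\[
\iint\xi'\big(\hat w\phi^\perp_x-\phi^\perp\hat w_x\big)\,dy\,dx=-2\iint\xi'\phi^\perp\hat w_x\,dy\,dx .
\]
Here we differentiated the orthogonality in \eqref{dec}. By \eqref{fiber}, this is also $o(1)\|\xi\|\|\phi^\perp\|$.

\emph{The terms with $Z$.} Let $Z_v=b_v\cdot\nabla u$. Since $Z_v$ solves the linearized equation,
\[
Q(Z)=\sum_v\int|\nabla\chi_v|^2Z_v^2=\sigma I(\zeta)+o(1)\|\zeta\|^2,\qquad
Q(Z,\phi)=\sum_v\int\langle\nabla\chi_v,\,Z_v\nabla\phi-\phi\nabla Z_v\rangle .
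\]
In the second formula only the strips matter, up to exponentially small errors. There $Z_v=b'w+b''u_x$, where $b'$ and $b''$ are the normal and tangential components of $b_v$.

Insert \eqref{dec}. The part containing $\phi^\perp$ is $o(1)\|\zeta\|\|\phi^\perp\|$, as in the previous paragraph. The part containing $\xi'$ is $\sigma\int\zeta'\xi'+o(1)\|\zeta\|\|\xi\|$. The remaining part is
\[
b''\iint\chi_v'\,\xi\,(u_xu_{xy}-u_yu_{xx})\,dy\,dx .
\]
It is exponentially small, because by \eqref{AC}
\[
u_xu_{xy}-u_yu_{xx}=\partial_y\Big(\frac{u_x^2+u_y^2}{2}-W(u)\Big).
\]
Since $K=0$ on the support of $\zeta$, adding the terms proves the lemma.
\end{proof}

\subsection{The vertices}
Let $U=U_v$. Let $Q_U$ be its second variation, $\mathcal L=-\Delta+W''(U)$, and $N(\phi)=\int_{\R^2}\phi^2/(1+|z|^2)$.

For $R>1$, let $\alpha=\alpha(d)$ equal $0$ for $d\leq R$ and $\pi/2$ for $d\geq R^2$, and be affine in $\log d$ in between. For $Q$ and for $Q_U$ we have
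\begin{equation}\label{ims}
Q(\phi)=Q(\phi\cos\alpha)+Q(\phi\sin\alpha)-\int|\nabla\alpha|^2\phi^2,\qquad\int|\nabla\alpha|^2\phi^2\leq\frac{C}{\log^2R}\,N(\phi).
\end{equation}

\begin{lemma}\label{vertex}
There are $\vartheta_0,\vartheta_1,\vartheta_2\in C_c^\infty(\R^2)$, with the matrix $(\int\vartheta_i\,\partial_lU)_{i,l=1,2}$ invertible, such that $Q_U(\phi)\geq cN(\phi)$ for all compactly supported $\phi\in H^1$ which are $L^2$-orthogonal to the three functions.
\end{lemma}

\begin{proof}
Choose $\phi_0\in C_c^\infty$ with $Q_U(\phi_0)<0$, and put $\vartheta_0=\mathcal L\phi_0$. Since $U$ has index one, $Q_U\geq0$ on the functions orthogonal to $\vartheta_0$. For $i=1,2$ put $\vartheta_i=\chi\,\partial_iU$, where $\chi\geq0$ is a cutoff equal to $1$ on a large disc.

Apply \cref{edges} with $Z=0$ and let $j\to\infty$. This gives $Q_U\geq cN$ on compactly supported functions vanishing on a fixed large disc. By \eqref{ims}, for every large $R$,
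\begin{equation}\label{garding}
Q_U(\phi)\geq\int_{D_R}|\nabla\phi|^2+cN(\phi)-C_R\int_{D_{R^2}}\phi^2 .
\end{equation}
Suppose that $\phi_n$ satisfy the three conditions, with $N(\phi_n)=1$ and $Q_U(\phi_n)\to0$. By \eqref{garding}, they subconverge weakly in $H^1_{loc}$ to some $\phi\neq0$ with $N(\phi)\leq1$. The Cauchy-Schwarz inequality for $Q_U$ gives $Q_U(\phi_n,\varphi)\to0$ for test functions $\varphi$ orthogonal to $\vartheta_0$. Also $Q_U(\phi_n,\phi_0)=0$. Hence $\mathcal L\phi=0$.

We show that $\phi$ is bounded. Elliptic estimates give $|\phi|+|\nabla\phi|\leq C(1+|z|)$. Along an end, choose coordinates in which $U=\pm\psi(y)+O(e^{-cx})$ on the sector $|y|<2\theta x$. Put
\[
a(x)=\frac1\sigma\int\phi\,\psi'(y)\,\eta_0\Big(\frac y{\theta x}\Big)\,dy .
\]
The equation gives $a''=O(e^{-cx})$, so $a$ is asymptotically affine. Since $\int_1^\infty a^2/x^2\leq CN(\phi)$, the function $a$ is bounded.

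Subtract from $\phi$ the four functions $a\psi'\eta_0$, cut off near the origin, and call the result $\tilde\phi$. Then $\mathcal L\tilde\phi$ decays exponentially and $N(\tilde\phi)<\infty$. Moreover, $\tilde\phi$ is orthogonal to $\psi'$ on the fibers, up to exponentially small errors. Let $\chi_\rho$ be a cutoff at radius $\rho$ which is constant on the fibers. The spectral gap gives
\[
c\|\chi_\rho\tilde\phi\|^2\leq Q_U(\chi_\rho\tilde\phi)+C=\int|\nabla\chi_\rho|^2\tilde\phi^2+\int\chi_\rho^2\tilde\phi\,\mathcal L\tilde\phi+C\leq C,
\]
uniformly in $\rho$. So $\phi$ is bounded in $L^2$ on unit discs, and hence it is bounded.

By \cref{liuwei}, $\phi=b\cdot\nabla U$. Orthogonality to $\vartheta_1$ and $\vartheta_2$ gives $b=0$, a contradiction.
\end{proof}

\subsection{The count}

\begin{proof}[\textbf{Proof of \cref{index}}]
We transplant the functions of \cref{vertex} to each point $z_v$, and take $R$ so large that they are supported in $\{d<R\}$.

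\emph{Upper bound.} Let $\phi\in H^1(M)$. For large $j$ there are unique vectors $b_v$, linear in $\phi$, such that $\tilde\phi=\phi-Z$ is orthogonal to $\vartheta_1$ and $\vartheta_2$ at every vertex. Put $\phi_1=\tilde\phi\cos\alpha$ and $\phi_2=\tilde\phi\sin\alpha$. Decompose $\phi_2=\xi\hat w+\phi^\perp$ as in \eqref{dec}. We impose $i(\Gamma)+\ind(\Gamma)$ linear conditions on $\phi$:
\begin{itemize}
\item $\tilde\phi$ is orthogonal to $\vartheta_0$ at every vertex;
\item $\zeta+\xi$ is $L^2$-orthogonal to the negative eigenspace of $I$.
\end{itemize}

Since $Z$ solves the linearized equation on $\{d\leq R^2\}$, we have $Q(Z,\tilde\phi)=Q(Z,\phi_2)$. By \eqref{ims},
\[
Q(\phi)\geq Q(Z+\phi_2)+Q(\phi_1)-\frac C{\log^2R}\big(N(\phi_1)+N(\phi_2)\big).
\]
For fixed $R$ and large $j$, \cref{vertex} and the convergence to $U_v$ give $Q(\phi_1)\geq cN(\phi_1)$. Non-degeneracy gives $I(\zeta+\xi)\geq c\|\zeta+\xi\|^2$.

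At the ends of the edges $\xi=0$. So the values of $\zeta+\xi$ there are the components of $b_v$ along two independent normals. Hence
\[
\e|b_v|^2\leq C\e\sup|\zeta+\xi|^2\leq C\|\zeta+\xi\|^2,
\]
and therefore $\|\zeta\|+\|\xi\|\leq C\|\zeta+\xi\|$. All these constants are independent of $R$. Taking $R$ and then $j$ large, \cref{edges} yields
\[
Q(\phi)\geq c\big(\|\zeta\|^2+\|\xi\|^2+\|\phi^\perp\|^2+N(\phi_1)\big).
\]
The right side vanishes only for $\phi=0$. Thus $\ind(u)+\nul(u)\leq\ind(\Gamma)+i(\Gamma)$.

\emph{Lower bound.} In the original metric, choose a space of normal sections of dimension $\ind(\Gamma)$ on which the second variation of length is negative definite. By density, we can take these sections to be smooth and constant near the vertices. Let $\Phi$ be one of them, rescaled.

Only two branches meet at each vertex, so there are unique $b_v$ with $\zeta=\Phi$ near the vertices. Put $\xi=\Phi-\zeta$. By \cref{edges}, $Q(Z+\xi\hat w)<0$ if $\Phi\neq0$.

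These functions solve the linearized equation on $\{d\leq R\}$. They are therefore $Q$-orthogonal to the $i(\Gamma)$ transplanted functions $\phi_0$, which have disjoint supports and satisfy $Q(\phi_0)<0$. Thus $\ind(u)\geq\ind(\Gamma)+i(\Gamma)$.
\end{proof}

\begin{proof}[\textbf{Proof of \cref{Cthm}}]
Replace $g$ by a metric $g'$ from \cref{flatten}. This changes neither $\ind(\Gamma)$ nor $i(\Gamma)$. Let $u_j$ be the solutions given by \cref{minmax} for $g'$ and $W_2$, with $\e_j\to0$.

By \cref{geod}, their energy measures subconverge to a sum of closed geodesics of total length $\omega_p(g')<L'$. By \cref{flatten} and (R2), this sum is $\Gamma$ with multiplicity one. By \cref{HT}(4), $\Gamma$ is the boundary mod $2$ of the region where $u_j\to1$. Finally, $\ind(u_j)\leq p\leq\ind(u_j)+\nul(u_j)$, so \cref{index} gives $p=\ind(\Gamma)+i(\Gamma)$.
\end{proof}

\section{Proof of \cref{A}}\label{proofA}

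Fix $L>\omega_p(g)$. By \cref{dense}, there are $L$-generic metrics $g_n$ converging smoothly to $g$. For large $n$ they are negatively curved and $\omega_p(g_n)<L$. All their closed geodesics are then strictly stable and have index zero. By \cref{B} and \cref{Cthm}, there are sets $\Gamma^n$ of distinct primitive closed $g_n$-geodesics, bounding mod $2$, with
\[
\ell_{g_n}(\Gamma^n)=\omega_p(g_n)\qquad\text{and}\qquad i(\Gamma^n)=p .
\]

In negative curvature, primitive closed geodesics correspond bijectively to primitive unoriented free homotopy classes. Only finitely many classes have bounded length. So, along a subsequence, the set of classes represented by $\Gamma^n$ is constant. Let $\Gamma_p$ be the set of $g$-geodesics in these classes. They are distinct and primitive, their union bounds mod $2$, and $\Gamma^n\to\Gamma_p$ smoothly. Hence $\ell(\Gamma_p)=\omega_p(g)$.

Any two branches of $\Gamma_p$ through a common point are transverse. So each such pair corresponds to exactly one crossing of $\Gamma^n$ for large $n$, and $\Gamma^n$ has no other crossings. Therefore $i(\Gamma_p)=p$. \qed

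\end{document}
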